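\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assmpt}{Assumption}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Critical Point and Convergence Rates for the KPZ Equation with a Wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\partial_tu=\frac12\partial_x^2u+au-u^{1+p}+u\xi$ on the line,
where $\xi$ is space-time white noise. It is the Cole--Hopf form of the KPZ equation with
a soft wall. We prove that its critical point is exactly $a=1/24$. At and below this value
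every solution dies out. Above it, every nonzero solution converges at a geometric rate to
one positive stationary solution. We also prove the scaling predicted in the physics
literature: at distance $\eps$ above the critical point, the mean of $-\log u$ at time $t$
has order $\min\{t^{1/3},\eps^{-1/2}\}$. We compare two copies driven by the same noise
through their ratio, and use auxiliary processes with a drift condition to show that the
ratio contracts along most polymer paths.
\end{abstract}

\bigskip
\begin{tabular}{cl}
\emph{Key words and phrases:} & KPZ Equation, Nonequilibrium Wetting, Multiplicative Noise,\\
 & Phase Transition, Convergence Rate, Monotone Coupling
\end{tabular}
\bigskip

\section{Introduction}

A basic question about a random system with an absorbing state is whether it is eventually
absorbed. If it survives, one wants to know whether it forgets its initial condition, how
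quickly it does so, and how the answers change as the threshold for survival is approached.

We take up these questions for the equation
\begin{equation}\label{eq:spde}
  \partial_tu=\tfrac12\partial_x^2u+au-u^{1+p}+u\,\xi ,\qquad x\in\R,\quad u\ge0 .
\end{equation}
Here $p>0$ and $a\in\R$ are constants, $\xi$ is space-time white noise, and the product is
in the It\^o sense. The case $p=1$ is the Fisher--KPP equation in a fluctuating environment,
and $p=2$ is the Allen--Cahn equation with multiplicative noise. The height $h=-\log u$
formally satisfies
\[
  \partial_th=\tfrac12\partial_x^2h-\tfrac12(\partial_xh)^2-a+e^{-ph}-\xi ,
\]
which is the Kardar--Parisi--Zhang (KPZ) equation for an interface above a soft wall.
Extinction of $u$ means that the interface leaves the wall.

Grinstein, Mu\~noz and Tu \cite{GMT,TGM} studied \eqref{eq:spde} as the basic model of the
multiplicative noise universality class, which also describes nonequilibrium wetting
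\cite{HLMP,Bar}. Scaling arguments and simulations lead to the following predictions (see
\cite{TGM} and the review \cite{Bar}). There is a single, continuous transition, located
where the interface without the wall has zero velocity. At that point the mean height grows
like $t^{1/3}$. At distance $\eps$ on the surviving side it saturates at order
$\eps^{-1/2}$, after a time of order $\eps^{-3/2}$.

The closest rigorous results that we know concern compact domains or discrete models.
Khoshnevisan, Kim and Mueller \cite{KKM} treated a family of equations on a circle that
includes \eqref{eq:spde} with $p=1,2$. They proved that there is a nontrivial invariant
measure for sufficiently weak noise and none for sufficiently strong noise, as predicted in
\cite{ZTPS}. F\"oldes and Stacy \cite{FS} gave criteria for persistence on bounded domains.
For branching random walks in a space-time random environment, whose survival probability
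obeys a discrete analogue of \eqref{eq:spde}, Comets and Yoshida \cite{CY} showed that the
sign of a polymer free energy decides survival, and Garet and Marchand \cite{GM} proved
extinction when it vanishes. We know of no earlier proof of the critical point of
\eqref{eq:spde} on the line, of convergence throughout its surviving phase, or of the
exponents above. These are the subject of this paper.

\subsection{The problem}

Fix $p>0$ and write $\eps:=a-\frac1{24}$.

\underline{Notation}: Let $\C$ be the set of continuous $f:\R\to[0,\infty)$ that grow at
most exponentially. Let $\rho_t$ be the heat kernel of $\frac12\partial_x^2$, and let
$G(s,y;t,x)$ be the Green's function of \eqref{eq:spde} without the term $-u^{1+p}$. It
depends on $a$ only through a factor $e^{a(t-s)}$. We put
$\G_{s,t}f(x):=\int G(s,y;t,x)f(y)\,dy$ and abbreviate $G(s,y;t,x)/\rho_{t-s}(x-y)$ to
$G/\rho$. Unspecified constants $c,C$ are positive and may change from line to line.

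We use the following facts from \cite{AJRS} (see also \cite{AKQ}).
\begin{itemize}
\item[(G)] Almost surely, $G$ is positive and satisfies the Chapman--Kolmogorov identity
for all arguments, and $G/\rho$ is continuous and extends continuously to $s=t$ with value
$1$. The kernel $G(s,\cdot\,;t,\cdot)$ depends only on the noise in $(s,t]$ and has mean
$e^{a(t-s)}\rho_{t-s}$. The law of $G/\rho$ is invariant under translations and under the
shears $(t,x)\mapsto(t,x+\lambda t)$. For $q\in\R$ and $T>0$, the supremum of $(G/\rho)^q$
over $|s|,|t|\le T$ and $|x|,|y|\le K$ has a mean that is at most polynomial in $K$.
\end{itemize}
Hence $G/\rho$ almost surely grows at most polynomially in $(x,y)$, locally uniformly in
time. Splitting time into unit steps and using Minkowski's inequality, we also get
\begin{equation}\label{eq:mom}
  \|G(s,y;t,x)\|_q\le e^{C_q(1+t-s)}\rho_{t-s}(x-y)\qquad(q\ge1).
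\end{equation}
The same references construct the polymer measures. For $f\in\C$ and a starting time $s$,
there is a finite measure $W^f_{t,x}$ on continuous paths $\gamma:[s,t]\to\R$ ending at $x$,
under which $(\gamma_s,\gamma_{r_1},\dots,\gamma_{r_k})$ has density
$f(y_0)G(s,y_0;r_1,y_1)\cdots G(r_k,y_k;t,x)$. The solution of \eqref{eq:spde} started from
$f$ at time $s$ is the unique continuous function with
\begin{equation}\label{eq:FK}
  u_t(x)=W^f_{t,x}\Big[\exp\Big(-\int_s^tu_r(\gamma_r)^p\,dr\Big)\Big].
\end{equation}
Appendix A constructs it for all $a$, $s$ and $f$ at once. We write $u_t=S_{s,t}f$, or
$S^a_{s,t}f$ when $a$ varies. Then $S_{s,t}=S_{r,t}S_{s,r}$ and $S_{s,t}f\le\G_{s,t}f$, and
$S_{s,t}f$ is everywhere positive unless $f\equiv0$. Section \ref{sec:mono} shows that
\[
  U_{s,t}:=\sup_{c>0}S_{s,t}c\qquad\text{and}\qquad\psi_t:=\lim_{s\to-\infty}U_{s,t}
\]
are well defined, and that $\psi$ is a stationary solution. Our first result identifies the
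two phases.

\begin{thm}\label{thm:main}
Let $f\in\C$, $u_t=S_{0,t}f$ and $K>0$.
\begin{enumerate}
\item If $a\le\frac1{24}$, then $\psi\equiv0$ and $\E\sup_{|x|\le K}u_t(x)\to0$, uniformly
in $f$.
\item If $a>\frac1{24}$, then $\psi$ is everywhere positive. There is $c=c(a,p)>0$ such that
for $f\not\equiv0$,
\[
  \E\sup_{|x|\le K}|u_t(x)-\psi_t(x)|\le C(a,p,f,K)\,e^{-ct}\qquad(t\ge2).
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:inv}
The invariant probability measures on $\C$ are exactly the mixtures of $\delta_0$ and the law
of $\psi_0$. The transition is continuous: $\E\psi_0(0)\to0$ as $a\downarrow\frac1{24}$.
\end{cor}

The second result gives the predicted growth, saturation height and crossover time.

\begin{thm}\label{thm:height}
There are $c,C$, depending only on $p$, such that for $0\le\eps\le\frac12$ and $t\ge2$ the
solution $u_t=S_{0,t}1$ satisfies
\[
  c\min\{t^{1/3},\eps^{-1/2}\}-C\;\le\;-\E\log u_t(0)\;\le\;C\min\{t^{1/3},\eps^{-1/2}\}.
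\]
For $\eps>0$, the same bounds with $t=\infty$ hold for $-\E\log\psi_0(0)$.
\end{thm}

Thus at a time much smaller than $\eps^{-3/2}$, the solution is still above $\psi$ by an
amount of order $\eps^{-1/2}$ on the logarithmic scale. The third result shows that at a
time much larger than $\eps^{-3/2}$ the gap is small on that scale, on average over $a$.

\begin{thm}\label{thm:relax}
There are $k_0,C$, depending only on $p$, such that for $0<\eps\le\frac14$, $k\ge k_0$ and
$t=k\eps^{-3/2}$,
\[
  \frac1\eps\int_{1/24+\eps}^{1/24+2\eps}
  \E\Big|\log\frac{S^a_{0,t}1(0)}{\psi^a_t(0)}\Big|\,da\;\le\;C\,\eps^{-1/2}\,\frac{\log k}{k}.
\]
\end{thm}

We do not remove the average in Theorem \ref{thm:relax}, and we do not determine the power
with which $\E\psi_0(0)$ vanishes at the critical point.

The value $1/24$ and the exponents enter through three known facts about the equation
without the wall. In each of them $a=\frac1{24}$.
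\begin{itemize}
\item[(K1)] $\PP[\log G(0,0;t,0)\le-rt^{1/3}]\le Ce^{-cr^2}$ for $t\ge1$ and $r\ge0$
\cite{CG1}.
\item[(K2)] Let $B$ be an independent two-sided Brownian motion and
$H(t,x):=\log\G_{0,t}e^B(x)$. For every $(t,x)$, the field $H(t+\cdot,x+\cdot)-H(t,x)$ has
the law of $H$ \cite{BG}. Also $\PP[|H(t,0)|\ge rt^{1/3}]\le Ce^{-cr}$ for $t\ge1$ and
$r\ge0$ \cite{CG2}.
\item[(K3)] $t^{-1/3}\log\G_{0,t}1(0)$ converges in law to a positive multiple of a GOE
Tracy--Widom variable \cite{QS,Vir}. In particular $\PP[\log\G_{0,t}1(0)\le-t^{1/3}]\ge c$
for all large $t$.
\end{itemize}

\subsection{Outline of the proof}

The plan comes from the analysis of a hierarchical Gibbs sampler by Jovanovski and Madras
\cite{JM}. They drive two ordered copies of their chain with the same randomness and
dominate one by a multiple of the other. The multiple never increases, and it contracts
towards $1$ whenever the state is neither too large nor too small. Auxiliary processes with
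drift conditions show that this happens often. The fact that order-preserving sublinear
maps do not expand ratios is classical; see \cite{Chu} for random systems.

On the line the supremum of a ratio is too large to be useful, so we follow the ratio
backwards along a polymer path. Section \ref{sec:mono} sets up the monotone coupling. In
Section \ref{sec:ratio} we show that the ratio contracts along the path at rate $pu^p$. The
difficulty is that the path depends on the noise, and might keep to regions where $u$ is
tiny. In Section \ref{sec:aux} we attach an auxiliary process to each unit interval, assume
a drift condition for it, and rule this out by a Peierls-type count. Section
\ref{sec:verify} verifies the condition for every $a>\frac1{24}$ and proves Theorem
\ref{thm:main}. Section \ref{sec:crit} makes the condition quantitative as
$\eps\downarrow0$, and proves Theorems \ref{thm:height} and \ref{thm:relax}.

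\section{Monotone coupling and the largest solution}\label{sec:mono}

All solutions are driven by the same noise. Let $V,V'\ge0$ be continuous on $[s,t]\times\R$,
and suppose that continuous functions $u,v$ satisfy
\begin{equation}\label{eq:two}
  u_r(x)=W^f_{r,x}\big[e^{-\int_s^rV}\big],\qquad v_r(x)=W^g_{r,x}\big[e^{-\int_s^rV'}\big]
  \qquad(s<r\le t),
\end{equation}
where the integrals are along the path. Assume that $g\not\equiv0$ and that $f$ vanishes
wherever $g$ does. Fix $x$, and let $Q$ be the probability measure
$v_t(x)^{-1}e^{-\int_s^tV'}W^g_{t,x}$. Put $R:=u/v$ and
\begin{equation}\label{eq:mart}
  M_r:=R_r(\gamma_r)\exp\Big(\int_r^t(V'-V)\Big).
\end{equation}
If $F$ is a bounded function of the path on $[r,t]$, then \eqref{eq:two} gives
$Q[FM_r]=v_t(x)^{-1}W^f_{t,x}[Fe^{-\int_s^tV}]$. Therefore $M$ is a continuous $Q$-martingale
as $r$ runs backwards from $t$ to $s$.

\begin{lem}\label{lem:comp}
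In \eqref{eq:two}, suppose that $f\le g$, and that $V\ge V'$ wherever $u\ge v$. Then $u\le v$.
\end{lem}

\begin{proof}
The case $g\equiv0$ is trivial. Suppose that $R_t(x)>1$. Let $\sigma$ be the largest $r$ with
$R_r(\gamma_r)\le1$, which exists because $f\le g$. On $[\sigma,t]$ we have $V\ge V'$ along
the path, so $M_\sigma\le1$. Optional stopping gives $R_t(x)=Q[M_\sigma]\le1$, a
contradiction. The same argument applies at every earlier time.
\end{proof}

In particular \eqref{eq:FK} has at most one continuous solution. For $v=S_{s,\cdot}g$ we take
$V'=v^p$, and write $q_x$ for the law of $\gamma_s$ under $Q$. It depends only on $g$ and the
noise in $(s,t]$, and is carried by $\{g>0\}$.

\begin{cor}\label{cor:rules}
Write $S=S_{s,t}$. For $f,g\in\C$, $\lambda\ge1$ and $\eta\ge0$:
\begin{enumerate}
\item if $f\le g$ then $Sf\le Sg$, and $S(\lambda f)\le\lambda Sf$;
\item $S^af\le S^{a+\eta}(e^{-\eta(t-s)}f)\le S^{a+\eta}f\le e^{\eta(t-s)}S^af$;
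\item $|Sf-Sg|\le\G_{s,t}|f-g|$;
\item $Sf(x)\ge Sg(x)\int\min\{f/g,1\}\,dq_x$ if $g\not\equiv0$.
\end{enumerate}
\end{cor}

\begin{proof}
Monotonicity is Lemma \ref{lem:comp}. Consider the three rescaled copies
\[
  \tilde u_r=\lambda^{-1}S_{s,r}(\lambda f),\qquad
  e^{\eta(t-r)}S^{a+\eta}_{s,r}(e^{-\eta(t-s)}f),\qquad
  e^{-\eta(r-s)}S^{a+\eta}_{s,r}f .
\]
Each satisfies \eqref{eq:two} with parameter $a$, datum $f$ and potential $b(r)\tilde u^p$.
The factor $b(r)$ is, respectively, $\lambda^p\ge1$, $e^{-p\eta(t-r)}\le1$ and
$e^{p\eta(r-s)}\ge1$. Lemma \ref{lem:comp} now gives (1) and (2).

Let $v=S_{s,\cdot}g$ and $w=S_{s,\cdot}(f\wedge g)$. Since $w\le v$,
\[
  W^{f\wedge g}_{t,x}\big[e^{-\int v^p}\big]\le w_t(x)\le Sf(x).
\]
The left side equals the right side of (4). It is also at least
$v_t(x)-\G_{s,t}(g-f)_+(x)$, which gives (3) by symmetry.
\end{proof}

The construction of $\psi$ is the usual one for monotone random systems \cite{Chu}.

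\begin{lem}\label{lem:max}
For fixed $s<t$, almost surely $U_{s,t}$ and $\psi_t$ lie in $\C$, $S_{s,t}f\le U_{s,t}$ for
all $f\in\C$, and $\psi_t=S_{s,t}\psi_s$. The function $\psi_t$ depends only on the noise up
to time $t$, and the law of $\psi$ is translation invariant. Moreover:
\begin{enumerate}
\item $m(t):=\E U_{0,t}(0)$ is finite and decreases to
$m_*:=\E\psi_0(0)\le a_+^{1/p}$;
\item $\sup_{t\ge1}\|S_{0,t}1(0)\|_{1+p}<\infty$, and $\E S_{0,t}1(0)\le1$ if $a\le1$;
\item either $\psi_0\equiv0$ almost surely, or $\psi_0$ is everywhere positive almost surely.
\end{enumerate}
\end{lem}

\begin{proof}
The identity $1-e^{-\int_s^tV}=\int_s^tV_re^{-\int_s^rV}dr$ turns \eqref{eq:FK} into
\begin{equation}\label{eq:duh}
  u_t=\G_{s,t}f-\int_s^t\G_{r,t}\big(u_r^{1+p}\big)\,dr .
\end{equation}
Let $v_t=S_{0,t}c$ and $\mu(t)=\E v_t(x)$, which does not depend on $x$. Since $v_r$ and
$\G_{r,t}$ are independent,
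\begin{equation}\label{eq:ode}
  \mu'=a\mu-\E v_t(0)^{1+p}\le a\mu-\mu^{1+p}.
\end{equation}
So $\mu$ lies below the solution of $y'=ay-y^{1+p}$ started from $+\infty$. That solution is
finite for $t>0$ and tends to $a_+^{1/p}$. If $c=1$ and $a\le1$, then \eqref{eq:ode} gives
$\mu\le1$. For $c=1$ and any $a$, it shows that $\int_{t-1}^t\E v_r(0)^{1+p}dr$ is bounded.
For $r\in[t-1,t]$, the bound $v_t\le\G_{r,t}v_r$ and \eqref{eq:mom} give
$\|v_t(0)\|_{1+p}\le C\|v_r(0)\|_{1+p}$. This proves (2).

Let $f_n$ be a monotone sequence in $\C$ with $\sup_{n,y}\E f_n(y)<\infty$. Almost surely
$\sup_nf_n$ is integrable against $(1+y^2)^{-1}dy$. By Corollary \ref{cor:rules}(3) and (G),
$S_{r,t}f_n$ then converges locally uniformly to a function of polynomial growth. Taking
$f_n=S_{s,r}n$ with $s<r<t$ shows that $U_{s,t}\in\C$. Corollary \ref{cor:rules}(3) also gives
$U_{s,t}=S_{r,t}U_{s,r}$ and $S_{s,t}f=\lim_nS_{s,t}(f\wedge n)\le U_{s,t}$. Hence $U_{s,t}$
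decreases as $s$ decreases. Taking $f_n=U_{-n,r}$ gives the statements about $\psi$, and (1).

Finally, $\psi_0=S_{-1,0}\psi_{-1}$ is either identically zero or everywhere positive. This
alternative is invariant under spatial shifts of $\xi$, which act ergodically.
\end{proof}

\section{The ratio of two copies}\label{sec:ratio}

Let $v=S_{s,\cdot}c$ for a constant $c>0$. With $Q$ as above, define a measure of total mass
at most $1$ by
\[
  \nu_x(dy):=Q\Big[\exp\Big(-p\int_s^tv_r(\gamma_r)^p\,dr\Big);\ \gamma_s\in dy\Big].
\]
It bounds the ratio of any other solution to $v$, from both sides.

\begin{lem}\label{lem:ratio}
Let $f\in\C$ be nonzero and $R:=S_{s,\cdot}f/v$. Then
\begin{equation}\label{eq:ratio}
  R_t(x)-1\le\int(R_s-1)\,d\nu_x,\qquad R_t(x)^{-p}-1\le\int(R_s^{-p}-1)\,d\nu_x .
\end{equation}
\end{lem}

\begin{proof}
First suppose that $n^{-1}\le f/c\le n$. By Corollary \ref{cor:rules}(1), the same bounds hold
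for $R$ at all times. Follow the path backwards, and evaluate $R$ and $v$ at
$(t-\tau,\gamma_{t-\tau})$. By \eqref{eq:mart}, $R$ is a continuous local martingale in $\tau$
plus a drift $v^pR(R^p-1)\,d\tau$. Let $E_\tau:=\exp(-p\int_0^\tau v^p)$. The drift of
$(R-1)E$ is
\[
  Ev^p\big(R^{1+p}-(1+p)R+p\big)\,d\tau\;\ge\;0 .
\]
By It\^o's formula and convexity, the drift of $R^{-p}$ is at least $pv^p(R^{-p}-1)\,d\tau$.
So $(R^{-p}-1)E$ also has nonnegative drift. Both processes are bounded, and hence are
submartingales. Comparing $\tau=0$ with $\tau=t-s$ gives \eqref{eq:ratio}.

For general $f$, apply this to $f_n=(f\wedge nc)\vee(c/n)$. The left sides converge by
Corollary \ref{cor:rules}(3). The right sides converge by dominated convergence, unless
$\int R_s^{-p}d\nu_x=\infty$, in which case the second inequality is trivial.
\end{proof}

The rate of convergence will be governed by the following quantity, in which $s=0$ and $c=1$:
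\begin{equation}\label{eq:Phi}
  \Phi(t):=\E\big[v_t(0)\nu_0(\R)\big]
  =\E\,W^1_{t,0}\Big[\exp\Big(-(1+p)\int_0^tv_r(\gamma_r)^p\,dr\Big)\Big].
\end{equation}

\begin{cor}\label{cor:jensen}
Let $F$ be a random nonzero element of $\C$, independent of the $\sigma$-field $\mathcal G$ of
the noise in $(s,t]$.
\begin{enumerate}
\item If $\E F(y)\le c$ for all $y$, then $\E[S_{s,t}F(x)\mid\mathcal G]\le S_{s,t}c(x)$.
\item If $\E F(y)\le D$ and $\E F(y)^{-p}\le D$ for all $y$, then
\[
  \E\big|S_{s,t}F(x)-S_{s,t}1(x)\big|\le(1+p^{-1})\,D\,\Phi(t-s).
\]
\end{enumerate}
\end{cor}

\begin{proof}
Both $v$ and $\nu_x$ are $\mathcal G$-measurable, so (1) follows from the first inequality in
\eqref{eq:ratio}. For (2), take $c=1$. Since $1-R\le(R^{-p}-1)/p$, Lemma \ref{lem:ratio} gives
$|R_t(x)-1|\le\int(F+p^{-1}F^{-p})\,d\nu_x$. Multiply by $v_t(x)$ and take expectations.
\end{proof}

It remains to show that $\Phi$ decays geometrically.

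\section{Auxiliary processes and a drift condition}\label{sec:aux}

Let $\chi(y):=(1-|2y-1|)_+$, a tent on $[0,1]$. For $T\ge2$ and $0<\delta\le1$, define
\[
  \Theta:=\sup_{x\in[0,1]}\frac{\delta}{S_{0,T}(\delta\chi)(x)} .
\]
This variable is small when a seed of size $\delta$ grows by a large factor in time $T$. Let
$\Theta_{k,j}$ be its translate to the time interval $((k-1)T,kT]$ and the column $[j,j+1]$.
For a solution $u_t=S_{0,t}f$, the auxiliary processes are
\[
  K_{k,j}:=\sup_{x\in[j,j+1]}\frac{\delta}{u_{kT}(x)} .
\]

\begin{lem}\label{lem:drift}
We have $K_{k,j}\le\Theta_{k,j}\max\{K_{k-1,j},1\}$. If $\E\Theta^\theta\le\frac12$ for some
$\theta>0$, then $\E(\delta/\psi_0(0))^\theta\le1$, and
$\kappa_j(t):=\sup_{x\in[j,j+1]}\E(\delta/u_t(x))^\theta$ satisfies
\begin{equation}\label{eq:drift}
  \kappa_j(t+nT)\le2^{-n}\kappa_j(t)+1 .
\end{equation}
\end{lem}

\begin{proof}
Apply Corollary \ref{cor:rules}(4) on $[t,t+T]$ with $g=\delta\chi(\cdot-j)$, and then Jensen's
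inequality. For $x\in[j,j+1]$ and any $\theta>0$ this gives
\[
  \Big(\frac{\delta}{u_{t+T}(x)}\Big)^\theta\le(\Theta')^\theta
  \int\max\Big\{1,\frac{\delta}{u_t}\Big\}^\theta dq_x ,
\]
where $\Theta'$ is a translate of $\Theta$ and $q_x$ is carried by $[j,j+1]$. The first claim
follows. The pair $(\Theta',q_x)$ is independent of $u_t$, so
$\kappa_j(t+T)\le\frac12(\kappa_j(t)+1)$, which gives \eqref{eq:drift}. Finally, use
$U_{-nT,0}\ge S_{-nT,0}1$ and monotone convergence to pass to $\psi_0$.
\end{proof}

For the rest of this section $a>0$, and we make an assumption that is verified in Section
\ref{sec:verify}.

\begin{assmpt}\label{as:A}
There are $T\ge2$ and $0<\delta\le1$ such that, with $L:=(a+1)T+3$,
\[
  \E\Theta^p\le\zeta:=\big(3e^2(2L+1)\big)^{-2}.
\]
\end{assmpt}

From now on in this section, $K_{k,j}$ refers to the solution $v_t=S_{0,t}1$. Call the cell
$(k,j)$ \emph{bad} if $K_{k,j}>1$. Call a sequence of integers $(j_1,\dots,j_n)$ \emph{slow} if
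$j_n=0$ and $\sum_k|j_{k+1}-j_k|\le Ln$.

\begin{lem}\label{lem:count}
Under Assumption \ref{as:A}, the following holds with probability at least $1-e^{-n}$. For
every slow sequence, fewer than $n/2$ of the cells $(k,j_k)$ are bad.
\end{lem}

For a path $\gamma$ on $[0,nT]$ ending at $0$, let $j_k:=\lfloor\gamma_{kT}\rfloor$. Given
$\eta>0$, let $A_k$ be the set of paths with
\[
  \int_{kT}^{kT+1}\Big(S_{kT,r}\big(\delta\chi(\cdot-j_k)\big)(\gamma_r)\Big)^p\,dr\le\eta .
\]
Call a path \emph{defective} if $(j_1,\dots,j_n)$ is not slow, or if it lies in $A_k$ for at
least $n/4$ indices $k\in\{1,\dots,n-1\}$. Let $N$ be the $W^1_{nT,0}$-measure of the defective
paths.

\begin{lem}\label{lem:paths}
There is $\eta>0$ such that $\E N\le2e^{-n}$ for all $n$.
\end{lem}

We prove these two lemmas in Section \ref{sub:proofs}. Together they give the main result of
this section.

\begin{prop}\label{prop:Phi}
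Under Assumption \ref{as:A}, $\Phi(nT)\le Ce^{-cn}$ for all $n\ge1$.
\end{prop}

\begin{proof}
Suppose that the event of Lemma \ref{lem:count} occurs and that $\gamma$ is not defective. Then
for at least $n/4-1$ indices $k\le n-1$, the cell $(k,j_k)$ is not bad and $\gamma\notin A_k$.
For such $k$ we have $v_{kT}\ge\delta\chi(\cdot-j_k)$, so by monotonicity
$\int_{kT}^{kT+1}v_r(\gamma_r)^pdr>\eta$. On this event, therefore, the quantity inside the
expectation in \eqref{eq:Phi} is at most
\[
  N+e^{-p\eta(n/4-1)}\,v_{nT}(0).
\]
Off the event it is at most $v_{nT}(0)$. Now apply Lemma \ref{lem:paths}, H\"older's
inequality and Lemma \ref{lem:max}(2).
\end{proof}

\subsection{Deferred proofs}\label{sub:proofs}

\begin{proof}[Proof of Lemma \ref{lem:count}]
No cell $(0,j)$ is bad, since $\delta\le1$. If $(k,j)$ is bad, let $i<k$ be the last index for
which $(i,j)$ is not bad. Lemma \ref{lem:drift} gives
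\begin{equation}\label{eq:run}
  \Theta_{i+1,j}\cdots\Theta_{k,j}\ge K_{k,j}>1 .
\end{equation}
Fix a slow sequence, and suppose that at least $n/2$ of its cells are bad. Take the largest $k$
for which $(k,j_k)$ is bad, and its interval $(i,k]$. Then take the largest bad index that is
at most $i$, and its interval, and continue in this way. We obtain disjoint intervals that
cover all the bad indices, so their total length is at least $n/2$. Each interval $(i,k]$
satisfies \eqref{eq:run} with $j=j_k$.

There are at most $3^n$ families of disjoint intervals in $\{1,\dots,n\}$. The variables
$\Theta_{k,j}$ from different time blocks are independent. By Markov's inequality, a given
family of total length at least $n/2$ has the property above with probability at most
$\zeta^{n/2}$. The number of slow sequences is at most
\[
  e^n\Big(\sum_{d\in\mathbb Z}e^{-|d|/L}\Big)^{n}\le\big(e(2L+1)\big)^n .
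\]
The product of the three bounds is $e^{-n}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:paths}]
The averaged measure $\E W^1_{nT,0}$ is $e^{anT}$ times the law of a Brownian motion run
backwards from $0$. If $(j_k)$ is not slow, then $\sum_k|\gamma_{(k+1)T}-\gamma_{kT}|>(L-1)n$.
By the exponential Markov inequality, such paths have averaged measure at most
\[
  e^{anT}\big(2e^{T/2}\big)^ne^{-(L-1)n}\le e^{-n}.
\]

Next let $\beta(\eta):=\sup_{z\in[0,1]}e^{-aT}\,\E W^1_{T,z}[A_0]$. For $b\ge2$, let $\mu_b$ be
the minimum of $(S_{0,r}(\delta\chi(\cdot-j))(y))^p$ over $|j|\le b+1$, $r\in[\frac12,1]$ and
$|y|\le b$. Almost surely $\mu_b>0$. A path in $A_0$ either leaves $[-b,b]$ or forces
$\mu_b\le2\eta$. Hence, for a standard Brownian motion $B$,
\[
  \beta(\eta)\le\PP\Big[\max_{r\le T}|B_r|\ge b-1\Big]
  +e^{-aT}\|\G_{0,T}1(0)\|_2\,\PP[\mu_b\le2\eta]^{1/2}.
\]
Letting $\eta\downarrow0$ and then $b\to\infty$ shows that $\beta(\eta)\to0$.

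The set $A_k$ involves only the path and the noise in $[kT,(k+1)T]$. Integrate out
$\gamma_0,\gamma_T,\dots$ in this order, using independence of the blocks and invariance under
integer shifts. For any set $I$ of indices this gives
\[
  \E W^1_{nT,0}\Big[\bigcap_{k\in I}A_k\Big]\le e^{anT}\beta(\eta)^{|I|}.
\]
The second kind of defect therefore has averaged measure at most
$2^ne^{anT}\beta(\eta)^{n/4}$. This is at most $e^{-n}$ if $\eta$ is small.
\end{proof}

\section{Verification of the drift condition}\label{sec:verify}

We begin with a pathwise lower bound. Write
\[
  Z_r:=\G_{0,r}1,\qquad J_T(x):=\int_0^T\G_{r,T}\big(Z_r^{1+p}\big)(x)\,dr .
\]

\begin{lem}\label{lem:lower}
Let $g\in\C$ be nonzero with $g\le1$, and let $Y:=\G_{0,T}g(x)$. For $\delta>0$,
\[
  \frac{\delta}{S_{0,T}(\delta g)(x)}\le\frac eY\Big(1+\frac{\delta^pJ_T(x)}{Y}\Big)^{1/p}.
\]
\end{lem}

\begin{proof}
Let $\delta'\le\delta$. Then $S_{0,r}(\delta'g)\le\delta'Z_r$, and
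$W^g_{T,x}[\int_0^TZ_r(\gamma_r)^pdr]\le J_T(x)$. Jensen's inequality in \eqref{eq:FK} gives
\[
  S_{0,T}(\delta g)(x)\ge S_{0,T}(\delta'g)(x)\ge\delta'Y\exp\big(-(\delta')^pJ_T(x)/Y\big).
\]
This holds for all $\delta'$ at once, so we may choose $(\delta')^{-p}=\delta^{-p}+J_T(x)/Y$.
\end{proof}

Let $\hat Y:=\inf_{x\in[0,1]}\G_{0,T}\chi(x)$ and $\hat J:=\sup_{x\in[0,1]}J_T(x)$. For
$0<\theta\le p$, Lemma \ref{lem:lower} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Theta}
  \E\Theta^\theta\le e^\theta\,\E\hat Y^{-\theta}
  +e^\theta\delta^\theta\big(\E\hat J^{2\theta/p}\big)^{1/2}
  \big(\E\hat Y^{-2\theta-2\theta/p}\big)^{1/2}.
\end{equation}

\begin{lem}\label{lem:neg}
There is $C=C(p)$ such that for $\eps\ge0$, $T\ge2$ and $0<\theta\le2+2p$,
\[
  \E\hat Y^{-\theta}\le C\exp\big(-\theta\eps T+C\theta^2T^{2/3}\big).
\]
\end{lem}

\begin{proof}
By (K1) and shear invariance, for $t\ge1$,
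\begin{equation}\label{eq:negG}
  \E\,G(0,y;t,x)^{-\theta}\le
  C\exp\Big(-\theta\eps t+C\theta^2t^{2/3}+\frac{\theta(x-y)^2}{2t}\Big).
\end{equation}
Also
\[
  \hat Y\ge\inf_{x,z\in[0,1]}G(T-1,z;T,x)\cdot\int_0^1\!\!\int_0^1\chi(y)\,G(0,y;T-1,z)\,dy\,dz ,
\]
and the two factors are independent. By (G), the first has moment of order $-\theta$ at most
$Ce^{-\theta\eps}$. For the second, use Jensen's inequality and \eqref{eq:negG}.
\end{proof}

\begin{lem}\label{lem:verify}
Let $a>\frac1{24}$. Then Assumption \ref{as:A} holds. Moreover, there is $C=C(a,p)$ such that
for each nonzero $f\in\C$,
\begin{equation}\label{eq:start}
  \E\,S_{0,t}f(y)^{-p}\le C_f\,e^{Ct}\qquad(t\ge1,\ |y|\le t).
\end{equation}
\end{lem}

\begin{proof}
Take $\theta=p$ in \eqref{eq:Theta}. By Lemma \ref{lem:neg}, the first term decays
exponentially in $T$, while $\zeta$ decays only like $T^{-2}$. Fix $T$ so that the first term
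is at most $\zeta/2$. By Minkowski's inequality, independence and (G),
\[
  \|\hat J\|_2\le C_T\int_0^T\!\!\int(1+|y|)^C\sup_{x\in[0,1]}\rho_{T-r}(x-y)\,dy\,dr<\infty .
\]
So the second term is at most $\zeta/2$ when $\delta$ is small.

For \eqref{eq:start}, apply Lemma \ref{lem:lower} with $g=f\wedge1$ and $\delta=1$. This gives
$S_{0,t}f(y)^{-p}\le e^p(Y^{-p}+J_t(y)Y^{-1-p})$. By \eqref{eq:mom},
$\|J_t(y)\|_2\le e^{Ct}$. Restrict the integral defining $Y$ to a compact interval on which
$g>0$. Jensen's inequality and \eqref{eq:negG} then give $\E Y^{-\theta}\le C_fe^{Ct}$ for
$\theta\le2+2p$ and $|y|\le t$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We now have what is needed for the first theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:rules}(3), independence and (G),
\begin{equation}\label{eq:sup}
  \E\sup_{|x|\le K}|u_{t+1}(x)-\psi_{t+1}(x)|\le C_K\int e^{-y^2/4}\,\E|u_t(y)-\psi_t(y)|\,dy .
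\end{equation}
For $t\ge1$ the expectation on the right is at most $2m(1)$. So pointwise bounds will suffice.

(1) Let $a\le\frac1{24}$, and let $\mathcal G$ be generated by the noise in $(0,s]$. Then
$\E[\psi_s(0)\mid\mathcal G]\le m_*\G_{0,s}1(0)$. By (K3), for large $s$ the right side is at
most $m_*e^{-s^{1/3}}$ with probability at least $c$. Markov's inequality gives
\[
  \PP\big[\psi_s(0)\le e^{-s^{1/3}/2}\big]\ge c-m_*e^{-s^{1/3}/2}.
\]
The law of $\psi_s(0)$ does not depend on $s$, so $\PP[\psi_0(0)=0]\ge c$. By Lemma
\ref{lem:max}, $\psi\equiv0$ and $\E u_t(y)\le m(t)\to0$. Now apply \eqref{eq:sup}.

(2) Let $a>\frac1{24}$, and take $T,\delta$ from Assumption \ref{as:A}. Lemma \ref{lem:drift}
gives $\E\psi_0(0)^{-p}\le\delta^{-p}$, so $\psi$ is positive.

Let $\ell\ge1$ be an integer and $s\ge\ell+1+T$. Choose $t_0\in[\ell+1,\ell+1+T)$ so that
$s-t_0$ is a multiple of $T$. Use \eqref{eq:start} at time $t_0$, and then \eqref{eq:drift}.
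This gives constants $C_1=C_1(a,p)$ and $C_f'$ such that
\begin{equation}\label{eq:cone}
  \E u_s(y)^{-p}\le2\delta^{-p}\qquad\text{whenever }|y|\le\ell+1\text{ and }s\ge C_1\ell+C_f' .
\end{equation}
Given a large $t$, put
\[
  n:=\lfloor c_1t\rfloor,\qquad s:=t-nT,\qquad\ell:=\big\lceil\sqrt{8(a+1)}\,nT\big\rceil .
\]
We choose $c_1=c_1(a,p)>0$ so small that the condition on $s$ in \eqref{eq:cone} holds for all
large $t$.

Let $\omega:\R\to[0,1]$ be continuous, equal to $0$ on $[-\ell,\ell]$ and to $1$ outside
$[-\ell-1,\ell+1]$. Put $F:=\max\{u_s,\omega\}$. By \eqref{eq:cone}, both $F$ and $\psi_s$
satisfy the hypothesis of Corollary \ref{cor:jensen}(2) with $D=1+m(1)+2\delta^{-p}$.
Proposition \ref{prop:Phi} therefore gives
\[
  \E|S_{s,t}F(x)-\psi_t(x)|\le Ce^{-cn}\qquad\text{for all }x .
\]
For $|x|\le\ell/2$, Corollary \ref{cor:rules}(3) gives
\[
  \E|S_{s,t}F(x)-u_t(x)|\le\E\,\G_{s,t}\omega(x)\le2e^{anT-\ell^2/(8nT)}\le2e^{-nT}.
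\]
Since $n$ and $\ell$ grow linearly in $t$, \eqref{eq:sup} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inv}]
Both $\delta_0$ and the law $\pi$ of $\psi_0$ are invariant. By Theorem \ref{thm:main}, if $u_0$
has law $\mu$, then the law of $u_t$ converges to $\mu(\{0\})\delta_0+(1-\mu(\{0\}))\pi$. This
identifies every invariant $\mu$. By Corollary \ref{cor:rules}(2), the value of $m_*$ at
$\frac1{24}+\eta$ is at most $e^{\eta t}$ times the value of $m(t)$ at $\frac1{24}$. Let
$\eta\downarrow0$ and then $t\to\infty$.
\end{proof}

\section{Behaviour near the critical point}\label{sec:crit}

In this section constants depend only on $p$. We shall use \eqref{eq:Theta} with $\theta$ of
order $T^{-1/3}$, and for this we need $\log\hat J$ to be at most of order $T^{1/3}$.

\begin{lem}\label{lem:J}
There are $c_2,C$ such that $\E\hat J^{\,c_2T^{-1/3}}\le C$ for $a=\frac1{24}$ and all $T\ge2$.
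\end{lem}

\begin{proof}
We dominate $Z^{1+p}$ by a solution of the linear equation, built from stationary solutions
with a slope. Let $\|\cdot\|_*$ be the Orlicz norm for the function $e^x-1$, and let $H$ be as
in (K2).

\emph{Step 1: a uniform bound on $H$.} By (K2), for integer $s,s',y,y'$,
\[
  \|H(s,y)-H(s',y')\|_*\le C\big(|s-s'|^{1/3}+|y-y'|^{1/2}\big).
\]
In this metric, the integer points of $[0,T]\times[0,T^{2/3}]$ can be covered by
$C(1+T^{1/3}/r)^5$ balls of radius $r$. The chaining inequality \cite[Section 2.2]{VW} bounds
the norm of the maximum of $|H|$ over these points by $CT^{1/3}$.

Next, $\E\sup_{[0,1]^2}e^{|H|}<\infty$. To see this, write
$e^{H(s,y)}=\int e^{B(z)}G(0,z;s,y)\,dz$. For the upper bound split the integral into unit
intervals, for the lower bound restrict it to $[-1,2]$, and in both cases apply (G). By
stationarity, the largest oscillation of $H$ over $O(T^{5/3})$ unit squares then has norm at
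most $C\log T$. Hence
\[
  \Big\|\sup_{[0,T]\times[0,T^{2/3}]}|H|\Big\|_*\le CT^{1/3}.
\]
The same bound holds for $H-B(jT^{2/3})$ on the translate of this box by $jT^{2/3}$. Combining
it with the Gaussian tail of $B(jT^{2/3})$, we find that $|H|$ exceeds $(r+|j|/4)T^{1/3}$
somewhere in the $j$th box with probability at most $Ce^{-c(r+|j|)}$.

\emph{Step 2: slopes.} Let $H^\sigma$ be defined like $H$, with $B(y)+\sigma y$ in place of
$B(y)$. By shear invariance, the field $H^\sigma(s,y)-\sigma y-\sigma^2s/2$ has the law of
$H(s,y+\sigma s)$. Put $\lambda:=T^{-1/3}$ and $\mu:=2(1+p)\lambda$. Summing the last estimate
over $j$ gives a random variable $\Xi\ge1$, with $\|\Xi\|_*\le C$, such that
\[
  \big|H^\sigma(s,y)-\sigma y-\tfrac12\sigma^2s\big|\le\Xi T^{1/3}+\tfrac14\lambda|y|
  \qquad(0\le s\le T,\ y\in\R,\ \sigma\in\{\pm\lambda,\pm\mu\}).
\]
For $\sigma\in\{\lambda,\mu\}$, the function $Y^\sigma:=e^{H^\sigma}+e^{H^{-\sigma}}$ solves the
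linear equation, and on $[0,T]\times\R$ it satisfies
\begin{equation}\label{eq:Ysig}
  e^{-\Xi T^{1/3}+(\sigma-\lambda/4)|y|}\le Y^\sigma(s,y)\le
  e^{C\Xi T^{1/3}+(\sigma+\lambda/4)|y|}.
\end{equation}

\emph{Step 3: domination.} At time $0$ we have $1\le e^{\Xi T^{1/3}}Y^\lambda$. By linearity,
$Z\le e^{\Xi T^{1/3}}Y^\lambda$ at all later times. Since
$\frac54(1+p)\lambda\le\mu-\frac14\lambda$, the bounds \eqref{eq:Ysig} give
$Z^{1+p}\le e^{C\Xi T^{1/3}}Y^\mu$ on $[0,T]\times\R$. As
$\G_{r,T}Y^\mu(r,\cdot)=Y^\mu(T,\cdot)$, we conclude that
\[
  \hat J\le Te^{C\Xi T^{1/3}}\sup_{x\in[0,1]}Y^\mu(T,x)\le e^{C\Xi T^{1/3}} .
\]
The lemma follows from $\|\Xi\|_*\le C$.
\end{proof}

Increasing $a$ from $\frac1{24}$ to $\frac1{24}+\eps$ multiplies $\hat J$ by at most
$e^{(1+p)\eps T}$. Let $c_3:=p\min\{1,c_2/2\}$. Inserting Lemmas \ref{lem:neg} and \ref{lem:J}
into \eqref{eq:Theta}, we obtain for $\eps\ge0$ and $T\ge2$
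\begin{equation}\label{eq:sharp}
  \E\Theta^\theta\le Ce^{-c_3\eps T^{2/3}}+C\delta^\theta e^{C\eps T^{2/3}},
  \qquad\theta=c_3T^{-1/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:height}]
\emph{Upper bound.} Let $T_\eps:=K_0\eps^{-3/2}$, with $T_0=\infty$. We choose the constant
$K_0\ge2$ so that the first term in \eqref{eq:sharp} is at most $\frac14$ whenever
$T\ge T_\eps$.

Suppose that $2\le t\le T_\eps$. Take $T=t$ and $\delta=1$. Then $u_t(0)\ge1/\Theta$, so
\eqref{eq:sharp} gives $\E u_t(0)^{-\theta}\le C$. By Jensen's inequality,
$-\E\log u_t(0)\le Ct^{1/3}$.

Suppose that $t>T_\eps$. Write $t=nT$ with $T_\eps\le T\le2T_\eps$. Choose $\delta$ so that
$\delta^\theta$ is a small constant, depending only on $p$, for which
$\E\Theta^\theta\le\frac12$. Then \eqref{eq:drift} gives
$\E u_t(0)^{-\theta}\le1+\delta^{-\theta}\le C$, so $-\E\log u_t(0)\le C\eps^{-1/2}$. With
$T=T_\eps$, Lemma \ref{lem:drift} also gives
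\begin{equation}\label{eq:psineg}
  \E\psi_0(0)^{-\theta}\le C,\qquad\theta=c_4\eps^{1/2},
\end{equation}
where $c_4=c_3K_0^{-1/3}$. This is the upper bound for $\psi$.

\emph{Lower bound.} Let $s:=\min\{t,(2\eps)^{-3/2}\}$, so that $\eps s\le\frac12s^{1/3}$. Let
$\bar u$ be the conditional expectation of $u_t(0)$ given the noise in $(t-s,t]$. Since
$a\le1$, Lemma \ref{lem:max} gives $\E\bar u\le1$ and $\bar u\le\G_{t-s,t}1(0)$. By (K3), if $s$
exceeds a suitable constant then $\log\bar u\le-\frac12s^{1/3}$ with probability at least $c$.
Using $\log\bar u\le\bar u$ off this event, we get
\[
  \E\log u_t(0)\le\E\log\bar u\le1-\tfrac c2\,s^{1/3}.
\]
For bounded $s$ it is enough that $\E\log u_t(0)\le0$. The same argument applies to $\psi$, with
$s=(2\eps)^{-3/2}$.
\end{proof}

For the last theorem we use the rescaled copies of Corollary \ref{cor:rules}(2). They exchange a
large change in the initial condition for a small change in $a$.

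\begin{proof}[Proof of Theorem \ref{thm:relax}]
Let $\Lambda(a):=\E\log\psi_0^a(0)$. This function is nondecreasing, and it is nonpositive for
$a\le1$. Fix $a$ in the range of integration and $0<\eta\le\eps/2$, so that $a+\eta\le1$. Write
$S=S_{0,t}$, and evaluate all solutions at $x=0$. Put $f^+:=\max\{1,\psi^a_0\}$ and
$f^-:=\min\{1,\psi^a_0\}$. Both $S^a1$ and $\psi^a_t$ lie between $S^af^-$ and $S^af^+$.

Let $F$ be spatially stationary and independent of the noise after time $0$, and let $g>0$ be a
constant. Corollary \ref{cor:rules}(4) and Jensen's inequality give, for any value of the
parameter,
\begin{equation}\label{eq:log}
  \E\log SF\ge\E\log Sg-\E\log_+\big(g/F(0)\big).
\end{equation}
Let $\Delta:=\E\log_+(2e^{-\eta t}/f^-(0))$. Since $\E f^+\le2$, Corollary \ref{cor:jensen}(1),
Corollary \ref{cor:rules}(2) and \eqref{eq:log} with $F=\psi_0^{a+\eta}\ge f^-$ give in turn
\[
  \E\log S^af^+\le\E\log S^a2\le\E\log S^{a+\eta}(2e^{-\eta t})\le\Lambda(a+\eta)+\Delta .
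\]
In the other direction, Corollary \ref{cor:rules}(2), then \eqref{eq:log}, and then Corollary
\ref{cor:jensen}(1) with $F=\psi_0^{a-\eta}$ give
\[
  \E\log S^af^-\ge\E\log S^{a-\eta}(e^{\eta t}f^-)\ge\E\log S^{a-\eta}1-\Delta
  \ge\Lambda(a-\eta)-\Delta .
\]
Since $\log_+z\le z^\theta/\theta$ and $\psi^a$ increases with $a$, the bound \eqref{eq:psineg}
gives $\Delta\le C\eps^{-1/2}\exp(-c_4\eps^{1/2}\eta t)$. By Theorem \ref{thm:height}, the
integral of $\Lambda(a+\eta)-\Lambda(a-\eta)$ over the range of $a$ is at most
\[
  2\eta\,\big|\Lambda(\tfrac1{24}+\tfrac\eps2)\big|\le C\eta\,\eps^{-1/2}.
\]
The average in the theorem is therefore at most
$C\eps^{-1/2}\big(\eta/\eps+\exp(-c_4k\eta/\eps)\big)$. Take $\eta=\eps\log k/(c_4k)$, which is
at most $\eps/2$ when $k$ is large.
\end{proof}

\section{A short look at other coefficients}

The results can also be read as a transition in the strength of the noise. For
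$D,\alpha,\beta,\sigma>0$, consider
\begin{equation}\label{eq:general}
  \partial_tw=D\,\partial_x^2w+\alpha w-\beta w^{1+p}+\sigma w\,\xi ,\qquad x\in\R .
\end{equation}
Put $x_0=2D/\sigma^2$ and $t_0=2D/\sigma^4$. Then $u_t(x):=(\beta t_0)^{1/p}\,w_{t_0t}(x_0x)$
solves \eqref{eq:spde} with $a=2D\alpha/\sigma^4$. Theorem \ref{thm:main} gives the following.

\begin{cor}
Equation \eqref{eq:general} has an invariant probability measure on $\C$ other than $\delta_0$
if and only if $\sigma^4<48D\alpha$. In that case every nonzero solution converges at a
geometric rate to the positive stationary solution, in the sense of Theorem \ref{thm:main}.
\end{cor}

For example, $\partial_tw=\partial_x^2w+w-w^3+\sigma w\xi$ and
$\partial_tw=\partial_x^2w+w-w^2+\sigma w\xi$ both have critical noise strength $48^{1/4}$ on the
line, and both die out at that value.

\section*{Appendix A}

We construct the solution of \eqref{eq:FK}, on the event of full probability where the pathwise
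statements of (G) and the polynomial bound on $G/\rho$ hold. On this event $\G_{s,t}f(x)$ is
continuous for $t\ge s$ and has at most exponential growth. If a Borel function $F_r(y)$ has at
most exponential growth in $y$, locally uniformly in $r$, then $\int_s^t\G_{r,t}F_r(x)\,dr$ is
continuous in $(t,x)$. Indeed, the times $r\in[t-\eta,t]$ contribute $O(\eta)$ locally
uniformly, and dominated convergence applies to the rest.

For $n\ge1$ let $V_n(z):=\min\{z_+^p,n\}$. The function $zV_n(z)$ is Lipschitz. By the
Chapman--Kolmogorov identity, the $k$th difference in the Picard iteration for
\[
  u^n_t=\G_{s,t}f-\int_s^t\G_{r,t}\big(u^n_rV_n(u^n_r)\big)\,dr
\]
is at most $(C_n(t-s))^k\,\G_{s,t}f/k!$. So there is a continuous solution $u^n$. Once the
bounded potential $V_n(u^n)$ is frozen, the equation is linear, and
$W^f_{t,x}[\exp(-\int V_n(u^n))]$ solves it too. By Gronwall's inequality the two agree. In
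particular $0\le u^n\le\G f$.

By Lemma \ref{lem:comp}, $u^n$ decreases in $n$. Its limit $u$ satisfies \eqref{eq:duh} by
dominated convergence, and so is continuous. Along each path $u^n$ is bounded by the continuous
function $\G f$, so \eqref{eq:FK} also passes to the limit.

For deterministic $f$, the process $u$ is adapted, and it has moments of all orders by
\eqref{eq:mom}. Insert the mild equation for $G$ into \eqref{eq:duh} and apply the stochastic
Fubini theorem. This shows that $u$ is a mild It\^o solution of \eqref{eq:spde}. In the same way
$u^n$ is the mild solution with the truncated, Lipschitz drift, so $u$ is the usual solution
obtained by removing the truncation.

\end{document}
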